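# Quantum Secret Sharing for General Access Structures From Arbitrary Classical Schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compiler is presented that turns any classical secret sharing scheme, linear or not, into a scheme for a quantum secret with the same access structure. Its only requirement is that no two authorized sets are disjoint, which no-cloning makes necessary. With $n$ parties, the total share size grows by a factor of at most $2(n+1)$, or $2(\sqrt n+1)$ per symbol for longer secrets. Earlier conversions required either algebraic structure in the scheme or a restricted access structure. The construction stores the secret as a superposition of errors on a CSS-type code whose qudits are purified runs of the classical scheme, and recovers it by coherent syndrome extraction. Consequently, every quantum access structure has a perfect scheme of size $1.5^{n+o(n)}$, and secret sharing with quantum shares is closed under duality up to a factor of $2n$. Moreover, some families of erasure patterns can be corrected with $2^{\tilde O(\sqrt n)}$ qubits although every stabilizer code needs $2^{n/2-O(\log n)}$.

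**Index Terms:** Secret sharing, CSS codes, nonlinear codes, erasure correction.

## I. Introduction

Classical secret sharing [2] and quantum secret sharing [3] were developed with the same algebraic tools, because a linear code yields both a classical scheme and, through the CSS construction [4], a quantum one. The two theories have since drifted apart. Following Liu and Vaikuntanathan [7], the best classical schemes for general access structures are nonlinear [8], and a nonlinear scheme has no associated CSS code. The question of whether an arbitrary classical scheme can be converted into a quantum scheme of comparable size goes back to Smith [6] in 2000. Smith handled linear and group homomorphic schemes, and Çakan, Goyal, Liu-Zhang and Ribeiro [9] handled special access structures. This work answers the question affirmatively for all schemes and all admissible access structures.

In the setting of interest, a dealer encodes an unknown quantum state into $n$ shares, one for each party. An access structure $\Gamma$ lists the authorized sets of parties. Every authorized set must recover the state, including its entanglement with any reference system. Every other set must learn nothing. Such a scheme exists if and only if any two authorized sets intersect [5], [6]. The figure of merit is the total number of qubits in the shares.

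Our construction resembles one that Lu and Jafar [1] used for private information retrieval with unresponsive servers. They build a CSS code on the part of a classical code that carries only interference. The desired symbols are applied as *errors*, and the receiver reads them from the syndrome despite the erasures. We store a quantum message in a similar way, with the randomness of a secret sharing scheme in the role of the interference.

### A. Challenges and Contributions

Three obstacles arise when the classical scheme is nonlinear.

1) *Superposition can destroy privacy.* The usual conversion replaces the distribution of the shares by the corresponding superposition. An unauthorized party may then learn about the secret from the coherences of its share (Example 1).

2) *There is no dual code.* In [1], the stabilizers come from translations by codewords and from the dual code. A nonlinear scheme need not have any translation symmetry. Keeping a copy of all the shares in a purifying system restores privacy and provides a substitute for translations, but this substitute acts on the purifying system.

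3) *The purifying system has to be stored somewhere.* It cannot be broadcast, and the party holding it may be erased. Protecting it with another quantum code would be circular, since it is larger than the secret.

Our contribution is the *anchored CSS code*, which does not protect any purifying system. It uses several purified runs of the classical scheme as the qudits of an outer linear code. Each purifying system is given to one party, called the anchor of that run. The secret is the outer syndrome. An authorized set can read every run, so it can extract the syndrome. It can also change any run anchored inside the set, because the parties outside the set are unauthorized. Thus it can correct the error, which leaves the secret in its own syndrome register. Since one error in any position accounts for a scalar syndrome, a single surviving anchor suffices.

### B. Comparison to related works

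Smith [6] converts monotone span programs into quantum schemes and characterizes when the direct superposition works. Combined with the linear schemes of [8], [10], this gives size $2^{0.7563n+o(n)}$, the best bound we know of that covers all quantum access structures. The compiler of [9] combines a classical scheme with a separately supplied quantum erasure code. It reaches $1.5^{n+o(n)}$ for *heavy* structures, in which all authorized sets are majorities, and for related classes. The missing ingredient in the general case was the erasure code. We construct that code from the classical scheme itself.

Several ingredients are borrowed.

- Masking a quantum secret with a classically shared key is due to Nascimento, Mueller-Quade and Imai [11], and is also the basis of [9].
- Making a private classical code coherent through Uhlmann's theorem is Devetak's method [12].
- Allerstorfer et al. [13] purify conditional disclosure of secrets to route a qubit between two sides. This is the closest precedent for our Lemma 1.
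- Superpositions of nonlinear network codes appear in [14]. Sun [15] observes that conditioning on a purifying party dualizes a classical entropy vector.

The new step is the distribution of the purifying systems among anchors under an outer code.

Linear secret sharing is closed under duality of access structures [16]. For general classical schemes we know of no polynomial bound on the cost of dualizing; see [17] for this problem. Theorem 2 gives such a bound when the shares may be quantum.

### C. Organization

Sections II and III give the preliminaries and the problem statement, and Section IV states the results. Section V studies classical schemes in superposition. Section VI introduces the anchored CSS code, and Section VII presents and analyzes the protocol. Section VIII concludes. Three proofs are deferred to the appendix.

## II. Preliminaries

### A. Miscellaneous

We write $[n]=\{1,\dots,n\}$ and $\mathcal A^c=[n]\setminus\mathcal A$. Logarithms are to base 2. For a system $P=P_1\cdots P_n$ in state $\rho$, the subsystem indexed by $\mathcal A$ is $P_{\mathcal A}$ and its state is $\rho^{\mathcal A}$. The trace distance is $\Delta(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$.

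### B. Access Structures

**Definition 1.** An *access structure* is a family $\Gamma$ of subsets of $[n]$ that is closed under supersets, with $\emptyset\notin\Gamma$ and $[n]\in\Gamma$. Its *dual* is
$$\Gamma^*=\{\mathcal A:\mathcal A^c\notin\Gamma\}.$$
It is *intersecting* if no two of its members are disjoint, or equivalently if $\Gamma\subseteq\Gamma^*$. We write $c$ for the smallest size of a member of $\Gamma$.

Every $\mathcal A\in\Gamma^*$ meets every $\mathcal A_0\in\Gamma$. Otherwise $\mathcal A^c$ would contain $\mathcal A_0$ and so belong to $\Gamma$.

### C. Quantum Information

On a $q$-dimensional qudit, let $\mathsf X|x\rangle=|x+1 \bmod q\rangle$ and $\mathsf Z|x\rangle=\omega^x|x\rangle$, where $\omega=e^{2\pi i/q}$.

**Proposition 1** (Quantum one-time pad [22]). Let $M$ consist of $\ell$ qudits, and let $\mathbf a,\mathbf b$ be independent and uniform in $\mathbb Z_q^\ell$. Applying $\mathsf X^{\mathbf a}\mathsf Z^{\mathbf b}$ to $M$ maps any state $\rho_{RM}$, on average, to $\rho_R\otimes I/q^\ell$.

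## III. Problem Statement

The *size* of a scheme is the sum over all parties of the logarithm of the dimension of the share.

### A. Classical Setting

A scheme for a $q$-ary classical secret assigns to each value $s$ a state $\rho_s$ of the shares $P_1\cdots P_n$. It is *perfect* for $\Gamma$ if the following hold.

**Correctness:** For every $\mathcal A\in\Gamma$, the states $\rho_s^{\mathcal A}$ have mutually orthogonal supports.

**Privacy:** For every $\mathcal B\notin\Gamma$, the state $\rho_s^{\mathcal B}$ does not depend on $s$.

An ordinary *classical scheme* is the special case in which each $\rho_s$ is diagonal, with entries $p(\xi\mid s)$. Otherwise we speak of *quantum shares*. A scheme for one bit is *$\epsilon$-statistical* if $\Delta(\rho_0^{\mathcal A},\rho_1^{\mathcal A})\ge1-\epsilon$ for $\mathcal A\in\Gamma$ and $\Delta(\rho_0^{\mathcal B},\rho_1^{\mathcal B})\le\epsilon$ for $\mathcal B\notin\Gamma$.

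The following published bounds are used only for Corollary 1 and Theorem 3.

**Proposition 2.**

(a) [8] Every access structure on $n$ parties has a perfect classical scheme for one bit, of size $1.5^{n+o(n)}$.

(b) [7], [18], [19] If $n$ is even and $\Gamma$ contains all sets larger than $n/2$ and no set smaller than $n/2$, then size $2^{\tilde O(\sqrt n)}$ suffices.

### B. Quantum Setting

A *quantum scheme* is a channel $\mathcal E$ from a secret system to $n$ shares. It is *perfect* for $\Gamma$ if the following hold.

**Correctness:** For every $\mathcal A\in\Gamma$, there is a channel $\mathcal D_{\mathcal A}$ with $\mathcal D_{\mathcal A}\circ\operatorname{tr}_{\mathcal A^c}\circ\,\mathcal E=\mathrm{id}$.

**Privacy:** For every $\mathcal B\notin\Gamma$, the channel $\operatorname{tr}_{\mathcal B^c}\circ\,\mathcal E$ has a constant output.

The scheme has *error $\delta$* if both conditions hold to within trace distance $\delta$ on every input, including inputs entangled with a reference. An *erasure code for $\Gamma$* is only required to satisfy correctness.

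## IV. Main Results

**Theorem 1.** Let $\Gamma$ be an intersecting access structure on $n$ parties. Suppose it has a perfect scheme of size $S$ for a $q$-ary classical secret, with classical or quantum shares. Then:

(i) $\Gamma$ has a perfect quantum scheme for one $q$-dimensional qudit, of size $2(c+1)S\le 2(n+1)S$.

(ii) For some $k\ge1$, $\Gamma$ has a perfect quantum scheme for $k$ such qudits, of size at most $2(\sqrt n+1)kS$. One can take $k=1$ or $k=c\lceil\log n\rceil$.

If the given scheme is instead an $\epsilon$-statistical scheme for one bit, then:

(iii) $\Gamma$ has a quantum scheme for one qubit, of size $2(c+1)S+c$ and error at most $(2c+4)\sqrt\epsilon$.

*Proof.* Parts (i) and (ii) are proved in Section VII, and part (iii) in Appendix B. ∎

**Remark 1.** A quantum scheme can also share a classical secret. Hence, for every intersecting $\Gamma$, the optimal sizes for sharing a qubit and for sharing a bit with quantum shares agree to within a factor of $2(n+1)$.

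**Corollary 1.** Every intersecting access structure has a perfect quantum scheme for one qubit, of size $1.5^{n+o(n)}<2^{0.585n+o(n)}$.

*Proof.* Apply Theorem 1(i) to Proposition 2(a). ∎

The compiler treats the given scheme as a black box, so any improvement of the classical exponent carries over unchanged. The same code also dualizes an access structure, intersecting or not.

**Theorem 2.** If $\Gamma$ has a perfect scheme of size $S$ for a $q$-ary classical secret, with classical or quantum shares, then $\Gamma^*$ has one with quantum shares of size $2cS\le2nS$.

*Proof.* See Section VI-C. ∎

For even $n$, put $b_n=\binom n{n/2}$. Let $\mathfrak M_n$ consist of the access structures that contain all sets larger than $n/2$, no set smaller than $n/2$, and exactly one set from each complementary pair of size $n/2$.

**Theorem 3.** Every $\Gamma\in\mathfrak M_n$ has an exact erasure code for one qubit, of size $2^{\tilde O(\sqrt n)}$. For all but a vanishing fraction of $\Gamma\in\mathfrak M_n$, every stabilizer erasure code for $\Gamma$ has size greater than
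$$\tfrac13\sqrt{b_n}=2^{n/2-O(\log n)}.$$

*Proof.* See Appendix C. ∎

**Remark 2.** For heavy structures, [9] already yields schemes that are smaller than stabilizer schemes. There the erasure code is a threshold stabilizer code, and the saving comes from the classical key. Theorem 3 gives a separation for erasure correction alone.

## V. Classical Schemes in Superposition

### A. Example 1: Two out of Three Parties

Let each share lie in $\{1,2,3,4\}$. For $s=0$, the three shares are equal and uniformly random. For $s=1$, they form a uniformly random triple of distinct values. Any two parties learn $s$ by comparing their shares, while a single share is uniform.

The direct conversion is $|s\rangle\mapsto\sum_\xi\sqrt{p(\xi\mid s)}\,|\xi\rangle$. For $s=0$, the state of party 1 is $I/4$. For $s=1$, each off-diagonal entry of that state equals $2/24$, because two ordered pairs of distinct values avoid any two given values. Party 1 therefore has information about $s$, so the direct conversion is not private.

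### B. Purified Blocks

Fix a perfect scheme $(\rho_s)$ of size $S$ for $\Gamma$, called the *base scheme*. Identify its $q$ secrets with the elements of an abelian group $G$. Let $E$ be a system of the same dimension as $P=P_1\cdots P_n$, and define
$$|\phi_s\rangle_{PE}=(\sqrt{\rho_s}\otimes I)\sum_x|x\rangle_P|x\rangle_E. \tag{1}$$
For a classical scheme this is $\sum_\xi\sqrt{p(\xi\mid s)}\,|\xi\rangle_P|\xi\rangle_E$.

The marginals of $|\phi_s\rangle$ on $P$ and $E$ are $\rho_s$ and $\rho_s^\top$. Since $[n]\in\Gamma$, the states $|\phi_s\rangle$ are orthonormal. We call $PE$ a *block*. It has size $2S$, and the states (1) span a virtual $q$-dimensional qudit inside it.

**Lemma 1.**

(a) *Reading.* If $\mathcal A\in\Gamma$, there is a projective measurement $\{\Pi_t\}_{t\in G}$ on $P_{\mathcal A}$ such that $\Pi_t|\phi_s\rangle=\delta_{st}|\phi_s\rangle$ for all $s,t$.

(b) *Shifting.* If $\mathcal A\in\Gamma^*$, then for each $a\in G$ there is a unitary $T_a$ on $P_{\mathcal A}E$ such that $T_a|\phi_s\rangle=|\phi_{s+a}\rangle$ for all $s$.

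*Proof.* See Appendix A. ∎

Reading does not need $E$, whereas shifting does. The next section exploits this difference.

## VI. Anchored CSS Code

### A. Construction

**Definition 2.** Let $H:G^N\to G^\ell$ be a surjective homomorphism, and let $\pi:[N]\to[n]$. Take $N$ blocks $P^{(j)}E^{(j)}$, $j\in[N]$. For $\mathbf s\in G^\ell$, define
$$|\bar{\mathbf s}\rangle=q^{-(N-\ell)/2}\sum_{\mathbf y\in G^N:\ H\mathbf y=\mathbf s}\ \bigotimes_{j=1}^N|\phi_{y_j}\rangle. \tag{2}$$
Party $i$ receives $P_i^{(j)}$ for every $j$. The system $E^{(j)}$ goes to party $\pi(j)$, the *anchor* of block $j$.

A set $\mathcal A$ is *well anchored* if every $\mathbf s\in G^\ell$ equals $H\mathbf d$ for some $\mathbf d$ supported on $\pi^{-1}(\mathcal A)$.

The states (2) are orthonormal, so $V:|\mathbf s\rangle\mapsto|\bar{\mathbf s}\rangle$ is an isometry. The code has size $2NS$.

On the virtual qudits, $|\bar{\mathbf 0}\rangle$ is the CSS code state of $\ker H$. The state $|\bar{\mathbf s}\rangle$ results from a shift error with syndrome $\mathbf s$. As in [1], the interference is absorbed into the code state and the message lies in the error space.

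**Lemma 2.**

(a) *Syndrome extraction.* Let $\mathcal A\in\Gamma$, and let $O$ be a register with basis $G^\ell$. A unitary on $O$ and the shares of $\mathcal A$ maps $|\bar{\mathbf s}\rangle|\mathbf 0\rangle_O$ to $|\bar{\mathbf s}\rangle|\mathbf s\rangle_O$ for all $\mathbf s$.

(b) *Correction.* Let $\mathcal A\in\Gamma^*$ be well anchored, and let $\mathbf a\in G^\ell$. A unitary $U_{\mathbf a}$ on the shares of $\mathcal A$ maps $|\bar{\mathbf s}\rangle$ to $|\overline{\mathbf s+\mathbf a}\rangle$ for all $\mathbf s$.

*Proof.* (a) Write $H\mathbf y=\sum_jH_j(y_j)$, where each $H_j:G\to G^\ell$ is a homomorphism. For each $j$, apply
$$R_j=\sum_{t\in G}\Pi_t^{(j)}\otimes\sum_{\mathbf o\in G^\ell}|\mathbf o+H_j(t)\rangle\langle\mathbf o|_O .$$
By Lemma 1(a), this leaves each term $\bigotimes_j|\phi_{y_j}\rangle$ of (2) unchanged and adds $H_j(y_j)$ to $O$. The total added is $H\mathbf y=\mathbf s$, which is the same for every term.

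(b) Choose $\mathbf d$ supported on $\pi^{-1}(\mathcal A)$ with $H\mathbf d=\mathbf a$. For each $j\in\pi^{-1}(\mathcal A)$, the set $\mathcal A$ holds $P^{(j)}_{\mathcal A}E^{(j)}$, so it can apply $T_{d_j}$ from Lemma 1(b). Together these unitaries replace $\mathbf y$ by $\mathbf y+\mathbf d$ in (2). This is a bijection from the vectors with syndrome $\mathbf s$ to those with syndrome $\mathbf s+\mathbf a$. ∎

The *basic parameters* are
$$G=\mathbb Z_q,\qquad \ell=1,\qquad N=c,\qquad H\mathbf y=y_1+\dots+y_c, \tag{3}$$
with $\pi$ a bijection onto a smallest authorized set $\mathcal A_0$. Every member of $\Gamma^*$ meets $\mathcal A_0$, and is therefore well anchored.

### B. Example 2: Example 1 Revisited

Here $c=2$. With parties 1 and 2 as anchors,
$$|\bar0\rangle=\frac{|\phi_0\rangle|\phi_0\rangle+|\phi_1\rangle|\phi_1\rangle}{\sqrt2},\qquad |\bar1\rangle=\frac{|\phi_0\rangle|\phi_1\rangle+|\phi_1\rangle|\phi_0\rangle}{\sqrt2}.$$
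Suppose party 1 is erased, together with $E^{(1)}$. Parties 2 and 3 compare their shares coherently in both blocks. This maps $\alpha|\bar0\rangle+\beta|\bar1\rangle$ to $\alpha|\bar0\rangle|0\rangle_O+\beta|\bar1\rangle|1\rangle_O$.

Controlled on $O=1$, they then act on $P_2P_3E$ of block 2. For each $u$, they exchange the two vectors
$$|u,u\rangle|u,u,u\rangle\quad\text{and}\quad\frac1{\sqrt6}\sum_{v,w:\ u,v,w\text{ distinct}}|v,w\rangle|u,v,w\rangle .$$
This exchanges $|\phi_0\rangle$ and $|\phi_1\rangle$ without touching $P_1$. The final state is $|\bar0\rangle\otimes(\alpha|0\rangle+\beta|1\rangle)_O$.

### C. Phase Errors and the Dual Structure: Proof of Theorem 2

Use the basic parameters. Encode a classical secret $b\in\mathbb Z_q$ as a phase error:
$$|\tilde b\rangle=q^{-1/2}\sum_{s\in\mathbb Z_q}\omega^{bs}|\bar s\rangle .$$

If $\mathcal A\in\Gamma^*$, the unitary $U_1$ of Lemma 2(b) acts only on the shares of $\mathcal A$, and $U_1|\tilde b\rangle=\omega^{-b}|\tilde b\rangle$. Measuring its eigenvalue reveals $b$ with certainty.

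If $\mathcal A\notin\Gamma^*$, then $\mathcal A^c\in\Gamma$. By Lemma 2(a), the set $\mathcal A^c$ can extract $s$ into $O$, apply $\mathsf Z$ to $O$, and undo the extraction. This maps $|\tilde b\rangle$ to $|\widetilde{b+1}\rangle$ without acting on the shares of $\mathcal A$. Their state is therefore the same for all $b$.

The size is $2cS$. ∎

## VII. Anchored CSS Protocol for Quantum Secret Sharing

### A. Protocol

Let $\Gamma$ be intersecting. Choose $H$ and $\pi$ so that every member of $\Gamma$ is well anchored. The secret consists of $\ell$ qudits. For masking, the basis labels $G$ are identified with $\mathbb Z_q$ by an arbitrary bijection.

**Protocol 1.**

1) **Masking:** The dealer draws a uniform key $(\mathbf a,\mathbf b)\in\mathbb Z_q^{2\ell}$ and applies $\mathsf X^{\mathbf a}\mathsf Z^{\mathbf b}$ to the secret.

2) **Encoding:** The dealer applies $V$ and distributes the systems as in Definition 2.

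3) **Key sharing:** Each of the $2\ell$ key symbols is shared by an independent, unpurified run of the base scheme. The dealer discards the key.

4) **Syndrome extraction:** An authorized set $\mathcal A$ prepares $O$ in state $|\mathbf 0\rangle$ and applies the unitary of Lemma 2(a).

5) **Correction:** Controlled on $O=\mathbf s$, it applies $U_{-\mathbf s}$ from Lemma 2(b).

6) **Unmasking:** It recovers the key, undoes the mask on $O$, and outputs $O$.

### B. Analysis of the Protocol

*1) Correctness.* Let $\mathcal A\in\Gamma$. Since $\Gamma$ is intersecting, also $\mathcal A\in\Gamma^*$, so both parts of Lemma 2 apply. Fix the key, and write a purification of the masked secret as $\sum_{\mathbf s}|\alpha_{\mathbf s}\rangle_R|\mathbf s\rangle$. Steps 4 and 5 act as
$$\sum_{\mathbf s}|\alpha_{\mathbf s}\rangle|\bar{\mathbf s}\rangle|\mathbf 0\rangle_O\ \longmapsto\ \sum_{\mathbf s}|\alpha_{\mathbf s}\rangle|\bar{\mathbf s}\rangle|\mathbf s\rangle_O\ \longmapsto\ \sum_{\mathbf s}|\alpha_{\mathbf s}\rangle|\bar{\mathbf 0}\rangle|\mathbf s\rangle_O . \tag{4}$$
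The code blocks end in the fixed state $|\bar{\mathbf 0}\rangle$, and $RO$ holds the masked input exactly. The key is recovered without error, so step 6 restores the secret.

*2) Privacy.* Let $\mathcal B\notin\Gamma$. For each value of the key, the key shares of $\mathcal B$ are in tensor product with the reference and the code blocks. Their state $\sigma$ does not depend on the key. By Proposition 1, averaging over the key leaves these systems in the state
$$\rho_R\otimes V(I/q^\ell)V^\dagger\otimes\sigma .$$
Thus $\mathcal B$ learns nothing, even if it is given all the code blocks.

*3) Size.* The blocks contribute $2NS$ and the key shares contribute $2\ell S$, for a total of $2(N+\ell)S$.

*4) Choice of parameters.* With the basic parameters (3), every member of $\Gamma\subseteq\Gamma^*$ is well anchored, and the size is $2(c+1)S$. This proves Theorem 1(i). It also proves Theorem 1(ii), with $k=1$, when $c\le\sqrt n$.

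Suppose $c>\sqrt n$, and let $m=\lceil\log n\rceil$. Take $m$ independent runs of the given scheme as the base scheme. It has $q^m$ secrets and size $mS$.

Factor $q^m$ into powers of distinct primes, and let $G$ be the product of the finite fields of those orders. Each field has at least $2^m\ge n$ elements. Set $N=n$, $\ell=c$ and $\pi(j)=j$. Over each field, let $H$ be a $c\times n$ Vandermonde matrix with distinct nodes.

Any $c$ columns of such a matrix are linearly independent, and every authorized set has at least $c$ members. Hence every authorized set is well anchored. The protocol shares $k=cm$ qudits of dimension $q$ with size
$$2(n+c)mS=2\left(\frac nc+1\right)kS\le2(\sqrt n+1)kS .$$
This completes the proof of Theorem 1(ii). ∎

**Remark 3** (Byzantine parties). Suppose a known set $\mathcal U$ is erased, and an unknown set from a family $\mathfrak B$ applies an arbitrary channel. Assume $(\mathcal U\cup\mathcal B\cup\mathcal B')^c\in\Gamma$ for all $\mathcal B,\mathcal B'\in\mathfrak B$. Purify the encoder and regard its environment as erased. Every product $K^\dagger K'$ of two error operators is then supported on a correctable erasure pattern. The Knill–Laflamme conditions [21] therefore hold, and the secret can still be recovered exactly.

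**Remark 4** (Running time). The theorems concern share size. We do not claim that the unitaries $T_a$ have small circuits whenever the base scheme does.

## VIII. Conclusion

Every classical secret sharing scheme for an intersecting access structure yields a quantum scheme whose size is larger by a factor at most linear in the number of parties. The conversion places the secret in the syndrome of an outer code over purified runs of the classical scheme, so that any surviving anchor can undo the error. It transfers the nonlinear classical bounds to quantum secrets, gives closure under duality for quantum shares, and produces erasure codes far smaller than any stabilizer code. It remains open whether the factor $\sqrt n$ for long secrets can be reduced to a constant, and which nonlinear schemes admit efficient quantum reconstruction.

## Appendix

### A. Proof of Lemma 1

(a) The states $\rho_s^{\mathcal A}$ have mutually orthogonal supports. Take the projectors onto these supports, and add the projector onto the remaining subspace to any one of them. The vector $|\phi_s\rangle$ lies in $\operatorname{supp}(\rho_s^{\mathcal A})$ tensored with the other systems, which gives the claim.

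(b) Since $\mathcal A^c\notin\Gamma$, all the states $|\phi_s\rangle$ have the same marginal on $P_{\mathcal A^c}$. Write it as $\sum_k\lambda_k|k\rangle\langle k|$, with $\lambda_k>0$ and the $|k\rangle$ orthonormal. Define vectors on $P_{\mathcal A}E$ by
$$|e_{s,k}\rangle=\lambda_k^{-1/2}\,(\langle k|\otimes I)|\phi_s\rangle,\qquad\text{so that}\qquad|\phi_s\rangle=\sum_k\sqrt{\lambda_k}\,|k\rangle|e_{s,k}\rangle .$$

For fixed $s$, the vectors $|e_{s,k}\rangle$ are orthonormal, by the form of the marginal. Moreover, $|e_{s,k}\rangle$ lies in the space of $P_{\mathcal A}$ tensored with $\operatorname{supp}(\rho_s^\top)$. These supports are orthogonal for different $s$, because $[n]\in\Gamma$. Hence the whole family $\{|e_{s,k}\rangle\}_{s,k}$ is orthonormal.

The map $|e_{s,k}\rangle\mapsto|e_{s+a,k}\rangle$ permutes this family. Extending it by the identity on the orthogonal complement gives the required unitary $T_a$. ∎

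### B. Proof of Theorem 1(iii)

Run Protocol 1 with the basic parameters and $q=2$, with one change. Replace $|\phi_s\rangle$ by
$$|\hat\phi_s\rangle=|\phi_s\rangle|s\rangle_F,$$
where the extra qubit $F$ goes to the anchor. These two states are exactly orthogonal, so $V$ is still an isometry. The size increases by $c$.

Let $\mathcal L$ be the span of the vectors $\bigotimes_j|\hat\phi_{y_j}\rangle$, tensored with $O$ and the reference. For comparison, define an *ideal* decoder that may act on all systems. Its operation $R_j^\circ$ adds $F^{(j)}$ to $O$. Its operation $T^\circ$ exchanges $|\hat\phi_0\rangle$ and $|\hat\phi_1\rangle$ in one block anchored in $\mathcal A$, and is applied controlled on $O$. These unitaries preserve $\mathcal L$ and implement (4) exactly.

*Reading.* For $\mathcal A\in\Gamma$, the Helstrom measurement [22] on $P_{\mathcal A}$ is projective and satisfies $\|\Pi_{1-s}|\phi_s\rangle\|^2\le\epsilon$ for both $s$. Use it to define $R_j$ as in Lemma 2. For any vector $|v\rangle$ on the systems outside block $j$,
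$$(R_j-R_j^\circ)\,|\hat\phi_s\rangle|v\rangle=\Pi_{1-s}|\hat\phi_s\rangle\otimes(\mathsf X_O^{1-s}-\mathsf X_O^{s})|v\rangle .$$
The right side has norm at most $2\sqrt\epsilon\,\|v\|$. The outputs for $s=0$ and $s=1$ are orthogonal, since they differ on $F^{(j)}$. Thus $R_j-R_j^\circ$ has norm at most $2\sqrt\epsilon$ on $\mathcal L$.

*Shifting.* Since $\mathcal A^c\notin\Gamma$, the marginals on $P_{\mathcal A^c}$ are within trace distance $\epsilon$. By the Fuchs–van de Graaf inequality and Uhlmann's theorem [22], some unitary $W$ on $P_{\mathcal A}E$ satisfies $\langle\phi_1|W|\phi_0\rangle\ge1-\epsilon$. Hence
$$\big\|W|\phi_0\rangle-|\phi_1\rangle\big\|=\big\|W^\dagger|\phi_1\rangle-|\phi_0\rangle\big\|\le\sqrt{2\epsilon}.$$
Define the unitary
$$T=W\otimes|1\rangle\langle0|_F+W^\dagger\otimes|0\rangle\langle1|_F .$$
By the same orthogonality argument, $T-T^\circ$ has norm at most $\sqrt{2\epsilon}$ on $\mathcal L$. The same bound holds for the controlled versions.

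*Total error.* Replace the ideal operations by the actual ones, starting from the last. Each replacement acts on a vector in $\mathcal L$, so the output vector changes by at most $(2c+\sqrt2)\sqrt\epsilon$ in total. This also bounds the trace distance. The two key bits are decoded incorrectly with probability at most $2\epsilon$. The correctness error is therefore at most $(2c+4)\sqrt\epsilon$.

For $\mathcal B\notin\Gamma$, replace both key sharings by sharings of $0$. This changes the joint state of the reference and the shares of $\mathcal B$ by at most $2\epsilon$. After the replacement, the privacy argument of Section VII-B applies exactly. ∎

### C. Proof of Theorem 3

Every $\Gamma\in\mathfrak M_n$ is intersecting, because two sets of size at least $n/2$ are disjoint only if they are complementary halves. Proposition 2(b) and Theorem 1(i) give the upper bound.

For the lower bound we use a counting argument of the kind that is standard for span programs [20]. By a stabilizer code we mean a code on $L$ qudits of a common prime dimension $p$ that encodes at least one qudit, with each physical qudit assigned to a party. Subsystem codes are allowed, and prime-power dimensions are included by splitting the qudits.

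The sets that can recover the encoded state are determined by two things: the assignment of qudits, and the subspace of $\mathbb F_p^{2L}$ that represents the stabilizer group, or the gauge group for a subsystem code.

Suppose the size satisfies $L\log p\le S$. Then there are:

- at most $S2^S\le2^{2S}$ choices of $(p,L)$;
- at most $p^{4L^2}\le2^{4S^2}$ subspaces;
- at most $n^L\le2^{S\log n}$ assignments.

So these codes give at most $2^{4S^2+S(\log n+2)}$ different families of recovering sets.

Now consider an erasure code for some $\Gamma\in\mathfrak M_n$. If $\mathcal A\notin\Gamma$, then $\mathcal A^c\in\Gamma$, so no-cloning prevents $\mathcal A$ from recovering the state. The recovering sets are therefore exactly the members of $\Gamma$, and each code serves at most one member of $\mathfrak M_n$.

There are $2^{b_n/2}$ members. With $S=\frac13\sqrt{b_n}$, the fraction of them served by a stabilizer code of size at most $S$ is at most
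$$2^{\frac49b_n+o(b_n)-\frac12b_n},$$
which tends to zero. ∎
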